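\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}


\begin{document}
\title{\bf Cox-Nagata Rings of Many General Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that general fat points on a smooth polarized variety impose
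conditions of maximal rank once the degree exceeds a constant times the
largest multiplicity. The constant depends only on the polarized variety and
on the number of distinct multiplicities. This proves the Fr\"oberg-Iarrobino
conjecture for sufficiently many linear forms in any number of variables,
with one threshold for all exponents. It also determines the Hilbert function
and an initial algebra of the non-Noetherian Cox-Nagata ring in its symmetric
degrees. The proof combines monomial degenerations, vector bundles on
hyperelliptic curves, and a sorting algorithm with a bounded number of rounds.
\end{abstract}

\section{Powers of many linear forms}

Let $\ell_1,\ldots,\ell_n$ be general linear forms in
$\C[\partial_1,\ldots,\partial_d]$, where $d\geq3$ and
$\partial_i=\partial/\partial z_i$. For $u\in\N^n$ put
$$I_u\,=\,\langle\ell_1^{u_1+1},\ldots,\ell_n^{u_n+1}\rangle .$$
Let $I^\perp_{(r,u)}$ be the space of forms of degree $r$ in $\C[z]$ that are
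killed by $I_u$, and let $\psi(r,u)$ be its dimension. The sum of these spaces
is the {\em Cox-Nagata ring}. Sturmfels and Xu \cite{SX} computed $\psi$ from
finite sagbi bases of that ring when $n\leq d+2$, and when $d=3$ and
$n\leq8$. For large $n$ the ring is not finitely generated, and explicit
formulas in that range are asked for in \cite[\S6]{SX}.

Put $N=d-1$. By \cite{EI}, the space $I^\perp_{(r,u)}$ consists of the forms
having multiplicity at least $m_j=(r-u_j)_+$ at the point
$\ell_j\in\PP^N$ for all $j$. A point of multiplicity $m$ has length
$\len(m)=\binom{m+N-1}{N}$, so
\begin{equation}\label{expected}
\psi(r,u)\,\,\geq\,\,\Bigl(\binom{r+N}{N}-\sum_{j=1}^n\len(m_j)\Bigr)_+ .
\end{equation}

\begin{example}\label{ex:few}
$(1<n<2^N)$ Let all $m_j$ equal $m$ and let $r=2m-2$. Restriction to the line
through two of the points shows that the conditions are dependent. For large
$m$ the right hand side of (\ref{expected}) is positive, so the inequality is
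strict. \qed
\end{example}

A degree bound that guarantees equality must therefore grow at least linearly
with $m$. Our main result supplies a linear bound.

\begin{thm}\label{main}
Let $X$ be a smooth complex projective variety of dimension $N\geq2$, let $L$
be an ample line bundle, and let $D\geq1$. There is an integer $C=C(X,L,D)$
with the following property. If $Z$ is a union of general fat points whose
multiplicities are at most $m$ and take at most $D$ distinct values, then
$$H^0(X,L^r)\,\longrightarrow\,H^0(Z,L^r|_Z)$$
is injective or surjective for every $r\geq Cm$.
\end{thm}

\begin{cor}\label{froberg}
For every $d$ there is an $n_0(d)$ such that, for all $n\geq n_0(d)$ and all
$r,u\in\N$, equality holds in (\ref{expected}) in degree $(r,u,\ldots,u)$.
The Hilbert series of
$\C[\partial]/\langle\ell_1^{u+1},\ldots,\ell_n^{u+1}\rangle$ is
$(1-q^{u+1})^n/(1-q)^d$, truncated before its first non-positive coefficient.
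\end{cor}

\begin{proof}
Take $n_0=(C+1)^N$ with $C=C(\PP^N,\cO(1),1)$. For $m\geq1$ we have
$n\len(m)\geq\binom{Cm+N}{N}$. So no form of degree $Cm$, and hence none of
lower degree, has multiplicity $m$ at the $n$ points. Higher degrees are
covered by Theorem~\ref{main}. For $r\leq2u+1$ the difference in
(\ref{expected}) is the coefficient of $q^r$ in the given series, and it is
non-positive at $r=2u+1$ because $n\geq2^N$.
\end{proof}

\begin{example}
$(d=4,\ n\geq n_0(4))$ For all $r\geq u$ we have
$$\psi(r,u,\ldots,u)\,=\,
\Bigl(\binom{r+3}{3}-n\binom{r-u+2}{3}\Bigr)_+ .$$
Thus one cubic polynomial governs all symbolic powers of the ideal of $n$ very
general points in $\PP^3$. \qed
\end{example}

The series in Corollary~\ref{froberg} was conjectured by Iarrobino \cite{Ia}
for all but a few small values of $n$; see \cite{BL} for a recent account.
Alexander and Hirschowitz \cite[Theorem 1.1]{AH} proved that general fat points
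of multiplicity at most $m$ have maximal rank in all degrees $r\geq r_0(m)$.
The number of points this requires depends on $m$. In the plane, the corollary
is known when $n$ is a square \cite{CM,Ev2}. For Nagata's inequality, Evain
\cite{Ev1} treated $N$-th powers $n$. Recently OpenAI \cite{O1,O2,O3} proved
Nagata's conjecture, and also the maximality of $n$-point Seshadri constants for
large $n$ in every dimension; see Ito's exposition \cite{Ito}. Together with
Kawamata-Viehweg vanishing, this determines $\psi$ for equal multiplicities
outside the window
$$n^{1/N}m\,\,\leq\,\,r\,\,\leq\,\,n^{1/N}(m+N-1)-N-1 .$$
The window contains the degree in which $\psi$ becomes positive, and
Theorem~\ref{main} closes it. We do not make $C$ explicit, we do not remove its
dependence on $D$, and we do not prove the conjectures for small $n$.

The paper is organized as follows. Section 2 collects the degenerations we
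use. In Section 3 we refine the method of \cite{O1,O3} until the error is small
compared with raising every multiplicity by one. The remaining error cannot be
removed by counting monomials alone, and Sections 4 and 5 develop a tool that
absorbs it. We regard fat points as elementary transformations of a vector
bundle on a curve, as in the treatment of $n=d+2$ in \cite[\S7]{SX}. The
handles of the curve carry out a sorting algorithm, adapted from Marberg and
Gafni \cite{MG}, and a bounded number of handles makes two given subspaces of
a fiber transversal. Section 6 degenerates our problem to one on such a curve.
Section 7 completes the proof and describes the initial algebra.

\section{Degenerations to monomials}

We put $\nu=N-1$ throughout. A {\em system} is a finite-dimensional space $V$
of holomorphic functions on a connected complex $N$-fold. Given a list $Z$ of
multiplicities, we evaluate $V$ on general fat points with these
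multiplicities and write $\rk_ZV$ for the rank. We call $Z$ {\em injective},
{\em surjective} or {\em of maximal rank} on $V$ if this evaluation is so. We
say that $V$ {\em degenerates} to $W$ if $\dim V=\dim W$ and
$\rk_ZV\geq\rk_ZW$ for all $Z$. Ranks are unchanged by restricting to an open
set or by changing coordinates, and they can only drop in a limit.

A finite set $S\subset\Z^N$ stands for the span of its Laurent monomials, and
a polytope stands for its set of lattice points. Affine unimodular maps
preserve all ranks. Every system degenerates to its set of initial exponents.

To {\em compress} $S$ along a coordinate axis is to replace the points of $S$
on each parallel line by equally many points in positions $0,1,2,\ldots$. This
is a degeneration. Indeed, substitute $1+\tau y$ for the corresponding variable
and let $\tau\to0$. By Vandermonde's determinant, the span of $c$ distinct
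powers tends to the polynomials of degree less than $c$. After a unimodular
change we can compress along any primitive vector. Compressions preserve
inclusions, so it suffices to follow an inner and an outer bound for $S$.

We write lattice points as $(x,k)$ with $k=(k_1,\ldots,k_\nu)$, and
$e_0,e_1,\ldots,e_\nu$ for the unit vectors. The {\em staircase} with
{\em profile} $\lambda$ is $\{(x,k)\in\N^N:x<\lambda(k)\}$. For $s\in\N$, to
{\em push} along $se_0-e_i$ is to compress along $k_i$ in the coordinates
$(x+sk_i,k)$ and then return to the old coordinates. Let $T(\sigma,\beta)$ be
the staircase with profile $\sigma(\beta-|k|)$. Evaluation at $n$ points of
multiplicity $m$ is bijective on $T(n,m)$, as one sees by placing the points on
the first axis.

The next lemma is the cutting method of Dumnicki \cite{Dum}, for several cells.

\begin{lem}\label{cut}
Let $\varphi_1,\ldots,\varphi_p$ be affine functions without ties on $S$, and
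let $S_i$ be the part of $S$ where $\varphi_i$ is smallest. If $Z$ is the union
of lists $Z_1,\ldots,Z_p$, then $\rk_ZS\geq\sum_i\rk_{Z_i}S_i$.
\end{lem}

\begin{proof}
Write the conditions using logarithmic derivatives. If
$\varphi_i=\langle w_i,\cdot\rangle+c_i$, translate the points of $Z_i$ by the
torus element $\tau^{w_i}$ and multiply their rows by $\tau^{c_i}$. Divide the
column of $b\in S$ by $\tau^{\min_i\varphi_i(b)}$. As $\tau\to0$ the matrix
becomes block diagonal.
\end{proof}

\begin{lem}\label{transfer}
Let $\varphi$ be linear. Suppose that $Z'$ is surjective on
$S\cap\{\varphi>c_-\}$ and injective on $S\cap\{\varphi>c_+\}$. Then there is a
set $S'$ between $S\cap\{\varphi\leq c_-\}$ and $S\cap\{\varphi\leq c_+\}$ such
that $Z'\cup Z''$ has maximal rank on $S$ whenever $Z''$ has maximal rank on
$S'$.
\end{lem}

\begin{proof}
Refine $\varphi$ to a monomial order. Let $S'$ be the set of lowest exponents
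in the kernel of the evaluation at $Z'$. The two hypotheses give the two
inclusions, and the kernel degenerates to $S'$.
\end{proof}

\section{Large simplices}

We shall prove Theorem~\ref{main} by excluding sequences of counterexamples.
In this section and in Section 6, all data depend on an index tending to
infinity, assertions are made for large values of the index, and
$$m\to\infty,\qquad t/m\to\infty,\qquad \mu=m+\nu/2 .$$
We write $a\asymp b$ if $a/b$ and $b/a$ are bounded, and $\Vol$ for $N!$ times
the volume. A real simplex $P$ is {\em large} if a translate of $P/t$ converges
to an $N$-dimensional simplex. A set {\em approximates $P$ with error $\delta$}
if it lies between real translates of $(1-\delta)P$ and $(1+\delta)P$. We put
$E(h_0,\ldots,h_\nu)={\rm conv}\{0,h_0e_0,\ldots,h_\nu e_\nu\}$.

The following lemma is the mechanism of \cite{O1,O3}, with a record of the
errors.

\begin{lem}\label{tune}
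Let $S$ approximate a large simplex $P$ with error $\delta\to0$. There is a
constant $c_0>0$ such that, for any $h_1,\ldots,h_\nu\leq c_0t$ with
$h_i\asymp t$, the set $S$ degenerates to a set between
$(1\pm\delta')E(h_0,\ldots,h_\nu)$. Here $h_0\cdots h_\nu=\Vol P$ and
$\delta'=\delta+O(1/t)$.
\end{lem}

\begin{proof}
Suppose a chord of length $h$, parallel to an axis, joins a vertex of a simplex
$P$ to the opposite facet. The projection $P'$ along that axis is a simplex.
Compress any translate of $\theta P$ along the axis. The $j$-th layer of the
result lies between translates of $(\theta-(j+1)/h)P'$ and $(\theta-j/h)P'$.
Repeat this in all layers at once. If the successive chords have lengths $h_i$,
then
\begin{equation}\label{straight}
\hbox{the final set lies between }\,
\Bigl(\theta-\sum_i1/h_i\Bigr)E(h)\,\hbox{ and }\,\theta E(h),
\end{equation}
and $\Vol E(h)=\Vol P$. For large $P$ we can use fixed directions, chosen in
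the interiors of vertex cones of the limiting simplices. So we may assume that
$P$ has the form $E(\cdot)$.

We now adjust one $h_i$ at a time, acting only on the two variables $x,y$ that
belong to $e_0,e_i$. The slices are triangles $\theta E(A,B)$ with
$A,B\asymp t$. A fixed shear followed by (\ref{straight}) lets us assume
$A\geq3B/2$. Let $G(x,y)=0$ be a Weierstrass equation of the elliptic curve
$\C^*/q^\Z$. The system $\theta E(A,B)$ has the basis $x^ay^bG^j$ with
$b\leq1$ and $a/A+(b+2j)/B\leq\theta$. Rescaling the normal coordinate $G$
degenerates it to $\bigoplus_jW_jG^j$, where $W_j$ lies between the spaces of
elliptic functions with a single pole of order at most
$2A(\theta-2j/B)\pm O(1)$.

The functions with pole order at most $p\geq1$ are $f/\vartheta^p$. Here
$f=\sum c_az^a$ satisfies $c_{a+p}=(-1)^pq^ac_a$, and $\vartheta$ is the
solution for $p=1$. Substitute $q^\alpha z$ for $z$, with $0<\alpha<1$
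irrational, and let $q\to0$. In each residue class modulo $p$ only the term
with $-\alpha p<a<(1-\alpha)p$ survives. Hence, up to an error $O(1/t)$ in
$\theta$, the slice becomes $\theta$ times the triangle with vertices
$$(-2\alpha A,\,0),\qquad(2(1-\alpha)A,\,0),\qquad(0,\,B/2).$$
A limit of the system $S$ lies between the limits of its two bounds, and we
replace it by its initial monomials. Shear by an integer $J$, so that the
triangle has width $w=2\alpha A+JB/2\geq2A$. Then (\ref{straight}) turns it
into $E(w,AB/w)$. The available values of $w$ are dense in $[2A,\infty)$, so we
reach every height $h_i\leq B/2$ with $h_i\asymp t$.
\end{proof}

The next lemma holds for all $N\geq1$, and we shall also use it in
dimension~$\nu$.

\begin{lem}\label{sharp}
Let $Q\to\infty$ and $\sigma\asymp Q^N$ be integers, let $\beta=m+O(1)$, and
put $v=\beta+\nu/2$. There is a sequence of compressions that takes every set
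between $(1\pm o(1/m))E(\sigma v/Q^\nu,Qv,\ldots,Qv)$ to a set between
$T(\sigma,\beta\pm o(1))$.
\end{lem}

\begin{proof}
The two bounds are staircases whose row lengths, while positive, drop by at
least one when $k_i$ grows by $Q$. For such a staircase, compression along
$e_0-Qe_i$ and then along the new rows merges each $Q$ consecutive rows into
one. Doing this for all $i$ gives the profile
$$\sigma Q^{-\nu}\sum_{c\in\{0,\ldots,Q-1\}^\nu}
\bigl(v-|k|-|c|/Q\bigr)_+\,+\,o(\sigma).$$
It is at least $\sigma(\beta-|k|-o(1))$. It equals $\sigma(\beta-|k|+o(1))$ for
$|k|\leq\beta-N$, it is $O(\sigma)$ for larger $|k|$, and it is zero for
$|k|\geq\beta+N$. The pushes below preserve every $T(\sigma,\cdot)$, so only
the upper bound needs work.

Fix a small $\varepsilon>0$ and put $H=x/\sigma+|k|-\beta$. After stage $i$,
call a point of our set {\em bad} if $H\geq(i+1)\varepsilon$. We maintain a
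constant $K$ such that all bad points satisfy $H\leq K$, $x\leq K\sigma$ and
$k_1,\ldots,k_i\leq K$. This holds for $i=0$. At stage $i$ we push along
$(\sigma-b)e_0-e_i$, where $b=\lfloor\varepsilon\sigma/(2K+1)\rfloor$. Each
step lowers $H$ by $b/\sigma$, and each line carries at most $2K+1$ bad points.
If a line has a position with $k_i\geq0$ and $H<i\varepsilon$, then all its
points end with $H<(i+1)\varepsilon$. Otherwise all its points are bad, and
they end with $k_i\leq2K$ after at most $K\sigma/b=O(1)$ steps. So the
assertion persists with a larger $K$. After stage $\nu$ a bad point would have
$H\leq O(1)-\beta<0$, so there is none. Now let $\varepsilon$ tend to zero
slowly.
\end{proof}

A {\em cluster of size $M$} is a list of multiplicities which is injective on
the polynomials of degree $<M$ and surjective on those of degree $\leq M$. A
point of multiplicity $M$ is an example. Shrinking a cluster to a point yields
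a scheme between the fat points of multiplicities $M$ and $M+1$. Thus a cluster
may be replaced by the former when proving injectivity, and by the latter when
proving surjectivity.

\begin{prop}\label{near}
Let $P$ be a large simplex and let $\eta>0$ be fixed. Let $Z$ consist of
$n\asymp(t/m)^N$ points of multiplicity $m$ and a fixed number of clusters of
sizes $M_j=o(t)$. Then $Z$ is surjective on $P$ if
$\Vol P\geq n(\mu+\eta)^N+\sum M_j^N$, and it is injective on $P$ if
$\Vol P\leq n(\mu-\eta)^N+\sum M_j^N$.
\end{prop}

\begin{proof}
We may rescale $P$ to get equality. Suppose first that there are no clusters.
Apply Lemma~\ref{tune} with $h_i=Q(\mu\pm\eta)$ for an integer $Q\asymp t/m$,
and then Lemma~\ref{sharp} with $\sigma=n$ and $\beta=m\pm\eta$. The result
contains $T(n,m)$ in the first case, and it is contained in $T(n,m)$ in the
second.

We continue by induction on the number of clusters. Put $M=M_1+N+1$ in the
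first case and $M=M_1-1$ in the second; if $M\leq0$ we drop the cluster. Fix a
large integer $J$. For $c>0$ define, by descending recursion,
$$w_\nu=M,\qquad h_i=(c+w_i)/J,\qquad w_{i-1}=w_iM/h_i .$$
By continuity we can choose $c$ with
$ch_1\cdots h_\nu=\lfloor n/2\rfloor(\mu\pm\eta)^N$. As $J$ is large,
Lemma~\ref{tune} takes $P$ to $E(h)$ with error $O(1/t)$, and $h_0/c\to2$. Cut
$E(h)$ by the two hyperplanes that contain $h_1e_1,\ldots,h_\nu e_\nu$ and meet
the first axis at $c$ and at $c+w_0$. The shear $x\mapsto x+J|k|$ takes the
middle piece to a translate of
$${\rm conv}\{0,\ w_0e_0,\ w_1e_0+h_1e_1,\ \ldots,\ w_\nu e_0+h_\nu e_\nu\}.$$
When we compress it along $e_1,\ldots,e_\nu,e_0$, all chords have length $M$.
By (\ref{straight}), with $\theta=1-O(1/t)$ for the inner bound, the first
cluster is surjective, respectively injective, on this piece. The other two
pieces approximate large simplices with error $O(1/t)$. They satisfy the
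hypothesis with $\eta/2$, one for $\lfloor n/2\rfloor$ points and one for the
rest of $Z$. Lemma~\ref{cut} finishes the proof.
\end{proof}

\section{Sorting monomials}

In this section and the next, {\em bounded} means bounded in terms of $N$, and
$m$ is large in terms of $N$. The monomial basis of $F=\Sym^{m-1}\C^N$ is
indexed by
$$\Delta\,=\,\{(k_0,\ldots,k_\nu)\in\N^N:\ k_0+\cdots+k_\nu=m-1\},
\qquad\rho=|\Delta|.$$
We use $k_1,\ldots,k_\nu$ as coordinates on $\Delta$, and we write $F_S$ for
the span of $S\subset\Delta$. The group $GL_N$ acts on $F$ by
$\varrho=\Sym^{m-1}\otimes\det$, with weights $(k_0+1,\ldots,k_\nu+1)$.

A {\em floor function} on $\Delta$ is a function $\omega=\lfloor w\rfloor$ with
$w$ real and affine. Integral affine functions, indicator functions of
half-spaces, and negatives of floor functions are floor functions. A {\em word}
is a product of matrices $\varrho(\gamma)$ and $\diag(\zeta^{\omega(k)})$,
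where $\gamma\in GL_N$, $\zeta\in\C^*$, and $\omega$ is a floor function.

\begin{thm}\label{sort}
There is a $\delta=\delta(N)>0$ with the following property. If $A,B\subset F$
have complementary dimensions, one of them at most $\delta\rho$, then
$\Theta A\cap B=0$ for some word $\Theta$ of bounded length.
\end{thm}

To {\em sort} a set along a family of parallel lines by a weight is to move its
points on each line to the positions of smallest weight. We need a variant of
the balancing steps in \cite{MG}.

\begin{lem}\label{mesh}
Given a set of points $(x,y)$ in $\{0,\ldots,b^2-1\}^2$, sort in turn
\begin{center}
(1) columns by $y$,\quad (2) rows by $(x-by)\bmod b^2$,\quad
(3) columns by $y$,\\
(4) rows by $x$,\quad
(5) columns by $b\lfloor y/b\rfloor+((y-x)\bmod b)$,
\end{center}
and then repeat (2) and (3). The resulting column heights differ by at most
$8$.
\end{lem}

\begin{proof}
A {\em band} consists of the $b$ rows with a given value of
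$\lfloor y/b\rfloor$. If its rows have between $p$ and $p'$ points, then after
(2) each column has between $\lfloor p/b\rfloor$ and $\lceil p'/b\rceil$ points
in that band. The row counts are monotone after (1), so the column counts
differ by at most $3b$ after (2). After (4) the column heights are monotone,
and at most four bands are neither full nor empty. Consider such a band, and
divide its columns into groups of $b$ consecutive ones. If the heights in a
group lie between $h$ and $h'$, then after (5) each row has between $h$ and
$h'$ points in that group. By monotonicity, the row counts in the band now
differ by at most $b$. So, when (2) is repeated, the band contributes at most
$2$ to the difference of two column counts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sort}]
Words are closed under inversion and transposition. Assume
$v=\dim A\leq\delta\rho$. We shall find a set $S_v$, depending only on $v$,
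such that $F_{S_v}$ is a limit of images of $A$ under words of bounded length.
The same then holds for $B^\perp$, taken with respect to the standard bilinear
form. Hence $\Theta A$ is complementary to $(\Theta'B^\perp)^\perp$ for
suitable words, and the theorem follows. Limits of this kind can be composed a
bounded number of times.

{\em Step 1: the available moves.} The copy of $GL_2$ on the variables $0$ and
$i$ acts on each line in direction $k_i$ by a twisted symmetric power. All
minors of a general element are non-zero there. To see this, write the element
as lower unipotent times diagonal times upper unipotent. The extreme term in
the Cauchy-Binet expansion is then a non-zero multiple of a product of two
Vandermonde determinants. Apply such an element to $F_S$, then apply
$\diag(\tau^\Omega)$, and let $\tau\to0$. This sorts $S$ in direction $k_i$ by
$\Omega$, where $\Omega$ is any real combination of boundedly many floor
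functions. Lexicographic comparisons of such weights, and the weights in
Lemma~\ref{mesh}, are of this form.

We can also sort only the lines in a half-space that is a union of lines. Let
$\lfloor w\rfloor$ be its indicator function. Then
$k_i\lfloor w\rfloor\equiv\lfloor(k_i+w)/2\rfloor-\lfloor k_i/2\rfloor$
modulo $2$. So a word of length two acts as the reflection $\diag(1,-1)$ on the
lines in the half-space and trivially on the others. A general element of
$SL_2$ is a product of two conjugates of this reflection.

{\em Step 2: entering a cube.} Choose $b$ with $m/(2\nu)\leq b^2\leq m/\nu$. By
Borel's fixed point theorem we may replace $A$ by a Borel-fixed space $F_S$. If
$S$ has a point with $k_\nu\geq h$, then $|S|\geq\binom{h+\nu}{\nu}$. Hence
$k_\nu<h=\lceil\varepsilon m\rceil$ on $S$, where $\varepsilon\to0$ with
$\delta$. For $i<\nu$ put $\kappa=4h/b^2$. Sort in direction $k_\nu$, filling
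the positions with $k_\nu<h+\kappa k_i$ from the top down. Only the top $h$ of
these positions on each line get used. So a line in direction $k_i$ now has at
most $h/\kappa+1+h<b^2$ points. Sort these lines by $k_i$. Now $k_i<b^2$, the
bound $h$ has grown by a bounded factor, and the other coordinates are
unchanged. If $\varepsilon$ is small, doing this for all $i<\nu$ brings $S$
into the cube $[0,b^2)^\nu$. From here on we keep it there, by comparing
$\lfloor k_i/b^2\rfloor$ first in every sort.

{\em Step 3: sorting the cube.} Order the cube lexicographically, with $k_\nu$
most significant. A {\em $j$-cell} is obtained by fixing
$k_{j+1},\ldots,k_\nu$. We claim that boundedly many sorts in the directions
$k_1,\ldots,k_j$ turn the part of $S$ in a given $j$-cell into an initial
segment, or into a final one, without changing $S$ on earlier $j$-cells. The
earlier cells are cut out by a half-space, so Step 1 lets us leave them alone.
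By symmetry we need only treat initial segments, and the case $j=1$ is clear.

Let $j>1$. Apply Lemma~\ref{mesh} to the planes $(k_i,k_j)$ for
$i=1,\ldots,j-1$. Each application replaces the heights in direction $k_j$ by
their averages over $k_i$, up to an error $8$. In the end they are within $8j$
of their mean. So boundedly many consecutive $(j-1)$-cells are neither full nor
empty. If there are two or more, use induction to make the first an initial
segment, and then the second a final segment. Their union meets any two columns
in numbers of points that differ by at most one. Sorting by $k_j$ therefore
reduces the number of such cells. When one is left, induction finishes the
claim. For $j=\nu$ we obtain the initial segment $S_v$ of the cube.
\end{proof}

\section{Bundles on hyperelliptic curves}

We begin on $\PP^1$, with coordinate $z$ and with $\cO_\infty=\C[[z^{-1}]]$. A
{\em marking} $(p,\gamma,\omega)$ consists of a point $p\in\C$, a matrix
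$\gamma\in GL_N$ and a floor function $\omega$. It requires of an $F$-valued
function $f$ that the $k$-th coordinate of $\varrho(\gamma)^{-1}f$ have order
at least $-\omega(k)$ at $p$. Markings at distinct points, together with a
lattice $U$ at $\infty$, define a vector bundle of rank $\rho$. It is
{\em balanced} if the degrees of its summands differ by at most one. This is an
open condition, and it implies that every twist has $H^0=0$ or $H^1=0$.

\begin{lem}\label{balance}
Let $U=\bigoplus_kz^{d_k}\cO_\infty$, where the integers $d_k$ differ by at
most $R$. Then $O(R)$ markings, whose floor functions come in pairs
$(\omega,-\omega)$, suffice to make the bundle balanced.
\end{lem}

\begin{proof}
Let $\cW$ be the current bundle, and suppose it is not balanced. Let $v$ be the
minimum of $\lfloor\delta\rho\rfloor$ and the multiplicities of the highest and
the lowest degree. Let $\cW_1$ be the sum of $v$ highest summands, and let
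$\cW_2$ be the sum of all but $v$ lowest ones. Cut out $T\subset\Delta$ with
$|T|=v$ by a half-space, and take new points $p,p'$. By Theorem~\ref{sort}
there are words of bounded length such that
$B=\Theta F_{\Delta\setminus T}$ is complementary to $\cW_1|_p$ and
$B'=\Theta'F_T$ is complementary to $\cW_2|_{p'}$. Require $f(p)\in B$, and
allow a simple pole at $p'$ with residue in $B'$. The new bundle has a
filtration with quotients
$$\cW_1(-1),\qquad\cW_2/\cW_1,\qquad(\cW/\cW_2)(1).$$
Its degrees stay in the old range, and both extreme multiplicities drop by at
least $v$. After boundedly many steps the range shrinks, so $O(R)$ steps give a
balanced bundle.

It remains to replace these conditions by markings. If $\Theta$ and $\Theta'$
lie in $\varrho(GL_N)$, they are markings with floor functions $-{\bf 1}_T$ and
${\bf 1}_T$. Any word is such an element, multiplied on the left by conjugates
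$\varrho(\gamma)\diag(\zeta^{\omega})\varrho(\gamma)^{-1}$ with $\zeta\neq1$.
We remove these factors one at a time, using
$$G(z)\,=\,\varrho(\gamma)\,
\diag\Bigl(\Bigl(\frac{z-p-\zeta\varepsilon}{z-p-\varepsilon}\Bigr)^{\omega}
\Bigr)\,\varrho(\gamma)^{-1}.$$
The value $G(p)$ is the factor in question. Multiplication by $G$ turns a
subspace condition $B_0$ at $p$, together with the markings
$(p+\zeta\varepsilon,\gamma,\omega)$ and $(p+\varepsilon,\gamma,-\omega)$, into
the single condition $G(p)B_0$. Near all other points, including $\infty$, we
have $G\to1$ as $\varepsilon\to0$. By openness, the replacement leaves the
bundle balanced.
\end{proof}

Each marking will now become a handle of a curve. We write $[\,:\,]$ for
relative dimension.

\begin{lem}\label{plumb}
There is a constant $c(N)$ with the following property. Let $A\geq1$ and
$g\geq c(N)A$ be integers. Let $U=\bigoplus_kU_k$, where the $U_k$ are linear
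subspaces with $z^{g-A}\cO_\infty\subset U_k\subset z^{g+A}\cO_\infty$. Then
there exist
\begin{itemize}
\item a smooth hyperelliptic curve $Y$ of genus $g$, with a Weierstrass point
$\infty$ and a local parameter $z^{-1}$ there that is odd under the involution,
and
\item a bundle $\cE$ on $Y$ of rank $N$ and degree $0$, with a frame at
$\infty$,
\end{itemize}
such that the sections of $\varrho(\cE)$ on $Y\setminus\infty$ with expansion
in $U$ form a space of dimension $\chi_+$. Here
$\chi=\rho(1-g)+[U:F\otimes\cO_\infty]$.
\end{lem}

\begin{proof}
By Riemann-Roch the dimension is at least $\chi_+$, so we need an upper bound.
As $s\to\infty$, the space $e^{s/z}U_k$ converges in a Grassmannian. The limit
is fixed by all $e^{s/z}$, so it equals $z^{d_k}\cO_\infty$ for some $d_k$.
Apply Lemma~\ref{balance} to this lattice. Add markings with $\omega=0$ until
there are $g$ markings $(p_j,\gamma_j,\omega_j)$.

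Next add the markings $(M-p_j,1,-\omega_j)$, with $M$ large. They can be removed
by the diagonal matrix $\prod_j\diag((z-M+p_j)^{-\omega_j})$. Since
$\sum_j\omega_j=0$, this matrix preserves the lattice at $\infty$, and it tends
to $1$ on compact sets as $M\to\infty$. So the bundle stays balanced. Translate
$z$ so that the new points are $-p_j$, and replace $-\omega_j$ by
$-\omega_j-1$ there. The bundle now has Euler characteristic $\chi$, and hence
it has $\chi_+$ independent sections. By semicontinuity there are at most
$\chi_+$ when the lattice is replaced by $e^{s/z}U$ with $s$ large. Call this
space of sections $H$. The factor $e^{s/z}$ is the image under $\varrho$ of a
scalar change of frame.

Let $u_j=(z-p_j)/\varepsilon$ and $v_j=(-z-p_j)/\varepsilon$ be coordinates on
small disjoint discs. Remove $|u_j|\leq\tau$ and $|v_j|\leq\tau$, and glue by
$u_jv_j=\tau$. We obtain a curve $Y_\tau$ of genus $g$. The involution
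$z\mapsto-z$ fixes $0$, $\infty$ and two points in each neck, so it is
hyperelliptic. Write $\omega_j=\lfloor w_j\rfloor$, where
$w_j(k)=\sum_i\alpha_{ji}(k_i+1)$ takes no integer value on $\Delta$. Glue the
trivial bundle along the $j$-th neck by
$\diag(\tau^{\alpha_{ji}})\gamma_j^{-1}$. This gives a flat bundle $\cE_\tau$,
which has degree zero.

Consider a section of $\varrho(\cE_\tau)$ with expansion in $e^{s/z}U$ and with
$L^2$-norm one on the circles $|u_j|=1$ and $|v_j|=1$. If its $k$-th coordinate
in the frame $\gamma_j$ is $\sum c_au_j^a$, then its $k$-th coordinate on the
other side of the neck is $\sum c_a\tau^{a+w_j(k)}v_j^{-a}$. Both sequences of
coefficients are bounded independently of $\tau$. Hence, along a subsequence
$\tau\to0$, such sections converge locally uniformly away from the points
$\pm p_j$. Only terms with $a+w_j(k)>0$ survive at $p_j$, and only terms with
$a+w_j(k)<0$ survive at $-p_j$. These are precisely our markings. So an
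orthonormal basis converges to an orthonormal family in $H$, and $Y_\tau$ has
the required property for small $\tau$.
\end{proof}

The outcome is an exact interpolation theorem whose hypotheses tolerate errors.
We abbreviate $k'=(k_1,\ldots,k_{\nu-1})$.

\begin{prop}\label{tube}
There is a constant $c'(N)$ with the following property. Let
$a_0,\ldots,a_\nu,g,A$ be positive integers with $g\geq c'(N)A$ and
$a_i\geq4g$. Put $n_k=\sum_ia_i(k_i+1)$ for $k\in\Delta$. Let $S$ be a
staircase whose non-empty rows are $(k',2k_\nu)$ and $(k',2k_\nu+1)$ for
$k\in\Delta$. Suppose that its row lengths satisfy
$$|2\lambda(k',2k_\nu)-n_k-g|\leq A,\qquad
|2\lambda(k',2k_\nu+1)-n_k+g|\leq A,$$
and that $\lambda(k',j)>\lambda(k',j+1)+g$ whenever both rows are non-empty.
Then $\sum a_i$ points of multiplicity $m$ have maximal rank on $S$.
\end{prop}

\begin{proof}
Let $U'_k$ be the space of Laurent series in $z^{-1}$ whose even part has pole
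order at most $2\lambda(k',2k_\nu)-2$ and whose odd part has pole order at most
$2\lambda(k',2k_\nu+1)+2g-1$. Apply Lemma~\ref{plumb} to $U_k=z^{-n_k}U'_k$,
with $A'=A+2$ in place of $A$. Write the curve $Y$ as $y^2=f(x)$ with
$\deg f=2g+1$.

Let $x$ and $y$ be the first and last variables of the system $S$, and put
$G=y^2-f(x)$. By the last hypothesis, replacing $y^{2j}$ by $G^j$ and
$y^{2j+1}$ by $yG^j$ in the monomials of $S$ gives another basis of $S$.
Rescaling the normal coordinate $G$ degenerates $S$ to
$$V\,=\,\bigl(F\otimes H^0(Y\setminus\infty,\cO)\bigr)\,\cap\,
\bigoplus_kU'_k ,$$
viewed as a system on $(Y\setminus\infty)\times\PP^\nu$ of degree $m-1$ on the
fibers. Since $\sum_kn_k=\len(m)\sum a_i$, we have
$\dim V-\len(m)\sum a_i=\chi$.

Every bundle on $Y$ deforms to a stable one \cite[Proposition 2.6]{NR}. The
conclusion of Lemma~\ref{plumb} is open, so we may take $\cE$ stable. Consider
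the maps $\iota:\cE\to\bigoplus_i\cO(a_i\infty)$ whose matrix at $\infty$ is
$\diag(z^{a_i})(1+O(z^{-2A'}))$. As $a_i-2A'-2>2g-2$, stability shows that such
maps exist and that they realize every $1$-jet at any given point
$p\neq\infty$. A multiple zero of $\det\iota$ at $p$ is a condition of
codimension two. So a general $\iota$ drops rank by one at $\sum a_i$ distinct
points $p$.

Near such a point, the image of $\iota$ is spanned by
$\pi l_0,l_1,\ldots,l_\nu$, where $\pi$ is a local parameter and the $l_i$ form
a basis of linear forms on $\PP^\nu$. The image of $\varrho(\iota)$ is spanned
by the products $\pi^{k_0+1}l_0^{k_0}\cdots l_\nu^{k_\nu}$. It consists exactly
of the forms having multiplicity at least $m$ at the point
$\pi=l_1=\cdots=l_\nu=0$. At $\infty$, the map $\varrho(\iota)$ takes $U$ onto
$\bigoplus U'_k$. Hence the evaluation of $V$ at these fat points has a kernel
of dimension $\chi_+$.
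\end{proof}

\section{From simplices to curves}

We return to the conventions of Section 3 and close the gap in
Proposition~\ref{near}.

\begin{thm}\label{core}
Let $S$ approximate a large simplex $P$ with error $o(1/m)$, and let $Z$ be as
in Proposition~\ref{near}. Then $Z$ has maximal rank on $S$.
\end{thm}

\begin{proof}
Suppose this fails along a subsequence. By Proposition~\ref{near}, we can
rescale $P$ by $1+o(1/m)$ to get $\Vol P=n\mu^N+\sum M_j^N$. Fix $\eta>0$,
small in terms of $N$. The constants in the terms $O(\cdot)$ that involve
$\eta$ depend only on $N$.

{\em Step 1: a prism.} Put $\theta=\nu/N$ and $v=m+\eta+(\nu-1)/2$. Let $n'$ be
a multiple of $N^N$ nearest to $n/2$. Apply Lemma~\ref{tune} with
$h_1=\cdots=h_\nu=h=Qv/\theta$, where $Q\asymp t/m$ is an even integer. Define
$l$ by $Nlh^\nu=n'\mu^N$, and put $\xi=x/(Nl)$ and $u=|k|/h$. Our simplex is
$\xi/\kappa+u\leq1$, where $\kappa\to2$. We remove in turn the regions
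$$\xi+u>1,\qquad\xi>1-\theta,\qquad u>\theta .$$
The first is a simplex, and its volume matches $n-n'$ points together with the
clusters. The second is a simplex whose volume matches $n'\theta^N$ points. In
both cases, lowering the threshold by $\tau$ makes room for a simplex of volume
larger by a factor $1+c\tau$, for a constant $c>0$. Raising the threshold
shrinks the volume likewise.

The third region is the preimage of a triangle in the $(u,\xi)$-plane. Such a
preimage is projectively equivalent to the product of a triangle and a
$(\nu-1)$-simplex. The staircase triangulation of that product is regular and
unimodular \cite[\S6.2]{DRS}. Suppose the triangle has area $\alpha$ and
vertices at $u=u_0,u_1,u_2$. Then the simplices of the preimage have volumes
$2\alpha\,u_0^{i_0}u_1^{i_1}u_2^{i_2}\,n'\mu^N$ with $i_0+i_1+i_2=\nu-1$. In
our case they match $n'(1-\theta)^2\theta^i$ points with $i<\nu$, and these
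numbers are integers. After raising or lowering the threshold by $\tau$, we use
the triangles with vertices
$$(\theta+\tau,0),\ (\theta+\tau,1-\theta-\tau),\ (1,0)
\quad\hbox{or}\quad
(\theta-\tau,0),\ (\theta-\tau,1-\theta),\ (1,0).$$
To first order, the volumes change by the factors $1-(2N-i/\theta)\tau$ and
$1+(N-i/\theta)\tau$. Note that $i/\theta<N$.

Take $\tau=\varepsilon/m$ for any fixed $\varepsilon>0$. At each of the three
cuts, Proposition~\ref{near} and Lemma~\ref{cut} verify the hypotheses of
Lemma~\ref{transfer}. Letting $\varepsilon\to0$ slowly keeps the error at
$o(1/m)$. We are left with a set between the $(1\pm o(1/m))$-fold dilates of
the prism
$$0\leq x\leq l,\qquad k\geq0,\qquad|k|\leq Qv,$$
and with $Na=n'\theta^\nu$ points of multiplicity $m$. Here $a\asymp Q^N$ is an
integer. With $\sigma=Q^\nu=o(a)$ we have
$\sigma l=a\mu^N/v^\nu=a(m+\nu+O(\eta))$.

{\em Step 2: two rows for each point of $\Delta$.} Apply Lemma~\ref{sharp} to
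the cross-section, with $k_\nu$ as its first coordinate. The cross-section now
lies between $k_\nu<\sigma(m-|k'|)$ and $k_\nu<\sigma(m+2\eta-|k'|)$. Put
$b=\sigma/2$. Compress along $e_0-be_\nu$ and then along the new rows. For a
rectangle of $l\times H$ lattice points, the $j$-th new row has length
$$(l-j)(H-bj)_+\,-\,(l-j-1)(H-bj-b)_+ .$$
This equals $bl+H-2bj-b$ when $H\geq b(j+1)$. Call $(k',j)$ a {\em main row}
if $j<2(m-|k'|)$, and an {\em extra row} if $j=2(m-|k'|)$. Put $y_i=k_i$ for
$0<i<\nu$, put $y_\nu=j/2-1/4$ and $y_0=m-1-y_1-\cdots-y_\nu$, and define
$$\Lambda_s\,=\,\frac{a(m+\nu)}{2}+\sum_{i=1}^\nu s_i(y_0-y_i)
\qquad\hbox{for }s\in\N^\nu .$$
Both bounds for our set have profile $\Lambda_s+O(\eta a)$ on the main rows,
with $s=(0,\ldots,0,\sigma)$. The outer bound also has extra rows of length at
most $l'=O(\eta am)$. There are no other rows. After each move below we relax
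the bounds, so that on the main rows they equal $\Lambda_s$ plus a constant.

{\em Step 3: removing the extra rows.} Let $y$ be one of the coordinates
$k_1,\ldots,k_{\nu-1},j$, and let $c$ be a positive integer. Shear by
$x\mapsto x-cy$, compress along $y$, and compress along $x$. Consider a line in
direction $y$ with $H$ main rows, whose lengths decrease and are at least
$\max(cH,l')$. Its row $y$ gains $c(H-1-2y)$ points. An extra row at $y=H$ adds
at most $c$ further points to each main row, and it is itself shortened by $cH$
or removed. So the move adds $c$ to $s_i$ if $y=k_i$, and it adds $2c$ to
$s_\nu$ if $y=j$. The error grows by $O(c)$. It does not grow at all if $y=j$
and there are no extra rows.

Perform this move in every direction with $c=\lceil\nu l'/m\rceil=O(\eta a)$.
Each extra row has a coordinate at least $m/\nu$, so all extra rows disappear.
Perform it once more with $y=j$ and $c=\lfloor a/20\rfloor$. The condition on
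the lengths holds each time, because the main rows have length
$am(1/2+O(\eta))$ before the last move. Our set now lies between the profiles
$\Lambda_s\pm O(\eta a)$, with $s_\nu=a/10+O(\eta a)$ and $s_i=O(\eta a)$ for
$i<\nu$.

{\em Step 4: conclusion.} When $j$ grows by one, $\Lambda_s$ drops by
$p=s_\nu+\frac12\sum_{i<\nu}s_i$. Put $g=\lfloor p\rfloor-1$. Both bounds are
stable under pushing along $(g+1)e_0-e_\nu$ and under compression along $x$.
Alternate these two moves until our set is stable as well; each change lowers
the sum of $x+(g+2)j$ over the set. Put $a_i=a-2s_i$ for $i\geq1$ and
$a_0=a+2\sum s_i$. Then $\sum a_i=Na$, and $2\Lambda_s$ equals $n_k+p$ and
$n_k-p$ on the two rows that belong to $k\in\Delta$. We have
$g=a/10+O(\eta a)$, so $a_i\geq4g$. For small $\eta$, Proposition~\ref{tube}
applies with $A=O(\eta a)$. Hence $Z$ has maximal rank on $S$, a contradiction.
\end{proof}

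\section{Maximal rank and the initial algebra}

We first prove the monomial form of Theorem~\ref{main}.

\begin{thm}\label{sets}
Fix a simplex $E=E(h_0,\ldots,h_\nu)$ and numbers $c,D$. There is a constant
$C$ with the following property. If $t\geq Cm$ and $S$ lies between $(t-c)E$
and $(t+c)E$, then every list of multiplicities $\leq m$ with at most $D$
distinct values has maximal rank on $S$.
\end{thm}

\begin{proof}
Take a sequence of counterexamples with $t/m\to\infty$. Adding or deleting
points, we may assume that the total length differs from $|S|$ by at most
$\len(m)$. Let the $i$-th class consist of $n_i$ points of multiplicity $m_i$.
Pass to a subsequence on which each $n_i$ and each $m_i$ is constant or tends
to infinity, and each $n_im_i^N/t^N$ converges. Call a class {\em small} if
this limit is zero.

A small class with $n_i$ constant is a union of boundedly many clusters of size
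$o(t)$. A small class with $n_i\to\infty$ is a single such cluster. This
follows from Theorem~\ref{core} if $m_i\to\infty$, and from
\cite[Theorem 1.1]{AH} if $m_i$ is constant.

If a class is not small and $m_i$ is constant, let $M\to\infty$ slowly through
values for which $\len(m_i)$ divides $\len(M)$. By \cite{AH}, a group of
$\len(M)/\len(m_i)$ of its points is bijective on the polynomials of degree
$<M$, so it specializes to one point of multiplicity $M$. The points left over
form a small class. We may therefore assume that $m_i\to\infty$ for each class
that is not small.

Let the first class be one of these. For each of the others, slice off a
simplex of volume $n_i\len(m_i)$, in the Euclidean sense, by a hyperplane
through $th_1e_1,\ldots,th_\nu e_\nu$. Perturb the hyperplane generically and
shift it by $O(1)$, so that it cuts off exactly $n_i\len(m_i)$ points of $S$.
All pieces approximate large simplices with error $O(1/t)$. By
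Theorem~\ref{core}, each of these classes is bijective on its piece, and the
first class together with the clusters has maximal rank on the last piece. By
Lemma~\ref{cut}, the whole list has maximal rank on $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L^p$ be very ample. General sections $s_1,\ldots,s_\nu$ of $L^p$ cut out a
flag of smooth irreducible subvarieties, ending in a curve $Y$ of some
$L$-degree $b$. Complete them to local coordinates at a point of $Y$, and
degenerate $H^0(X,L^r)$ to its set of flag valuations. The row $k$ is empty
unless $j=r-p|k|\geq0$. Its number of points is at most $h^0(Y,L^j)$, and it is
at least the rank of $H^0(X,L^j)\to H^0(Y,L^j)$. Both numbers are $bj+O(1)$.
After compressing the rows, we obtain a set between
$(r\pm c)E(b,1/p,\ldots,1/p)$ for a constant $c$. Now apply
Theorem~\ref{sets}.
\end{proof}

Theorem~\ref{sets} allows any set between two consecutive simplices, so it also
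identifies initial monomials. The symmetric part of the Cox-Nagata ring is the
subalgebra $\bigoplus_{r,u}I^\perp_{(r,u,\ldots,u)}\,w^u$ of $\C[z,w]$.

\begin{cor}
Let $n$ be large in terms of $d$, and let $\ell_1,\ldots,\ell_n$ be very
general. For the reverse lexicographic order on $\C[z]$, the initial algebra of
the symmetric part is spanned by the products $z^bw^u$ in which $z^b$ is one of
the
$$\Bigl(\binom{r+N}{N}-n\len\bigl((r-u)_+\bigr)\Bigr)_+$$
largest monomials of degree $r=|b|$.
\end{cor}

\begin{proof}
Let $m=r-u>0$, and suppose that the displayed number is positive. After setting
$z_d=1$, the $n\len(m)$ smallest monomials of degree $r$ form a set $S$ between
two consecutive dilates of $E(1,\ldots,1)$. The size of these dilates exceeds
$Cm$ when $n$ is large, independently of $m$. By Theorem~\ref{sets}, no
non-zero element of $I^\perp_{(r,u,\ldots,u)}$ is supported on $S$. So no
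initial monomial lies in $S$, and the dimension count gives the claim.
\end{proof}

The proof of Proposition~\ref{tube} needs many points of exactly the same
multiplicity, and each cluster in Proposition~\ref{near} costs a constant
factor. We close with what these two limitations leave open.

\begin{problem}
Can the constant in Theorem~\ref{main} be chosen independently of $D$? Can it
be chosen independently of $N$ when $X=\PP^N$? Example~\ref{ex:few} shows that
it is at least $2$.
\end{problem}

\end{document}
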